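\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\D}{\mathcal{D}}
\newcommand{\Co}{\mathcal{C}_0}
\newcommand{\M}{\mathcal{M}_B}
\newcommand{\HH}{\operatorname{H}_m}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{The Domain of Definition of Complex Hessian Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the $m$-subharmonic functions on which the complex Hessian operator is well defined. This confirms a conjecture of B\l ocki from 2005, previously known for $m=2$ and $m=n$. The characterization holds on every Hermitian manifold, and it extends the Hessian operator of Ko\l odziej and Nguyen from bounded functions to its natural domain. The proof rests on a uniform boundedness principle, and on a weighted mass of Perron envelopes that is monotone in spite of the torsion of the metric. We also show that the domain is a convex cone on which the whole current $(dd^cu)^m$ is defined and continuous from above.
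\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

When Bedford and Taylor defined the complex Monge--Amp\`ere operator on locally bounded plurisubharmonic functions~\cite{BT76,BT82}, it remained to be seen how far the definition could be pushed. Examples of Kiselman~\cite{Kis84} and Cegrell~\cite{Ceg86} showed that it cannot reach all functions: the masses of smooth approximants may blow up, and two approximations may lead to different limits. The exact domain was eventually found by Cegrell~\cite{Ceg04} and B\l ocki~\cite{Blo04,Blo06}. In this paper we find it for the complex Hessian operator
\[
\HH(u)=(dd^cu)^m\wedge\omega^{n-m},\qquad 2\leq m\leq n,
\]
on a Hermitian manifold $(X,\omega)$ of dimension $n$. The background material is collected in Section~\ref{sec:prel}.

A \emph{regularization} of an $m$-subharmonic function $u$ on an open set $U\subset X$ is a sequence of smooth $m$-subharmonic functions on $U$ that decreases to $u$. Following B\l ocki~\cite{Blo05}, we write $u\in\D_m$ if there is a Radon measure $\HH(u)$ such that $\HH(u_j)\to\HH(u)$ weakly for every regularization $(u_j)$ on every open set. This condition is local and is not affected by adding constants, so we may assume that $u<0$. Every regularization is then eventually negative on each compact set, and we consider only negative ones. For a smooth $m$-subharmonic function $v<0$, put
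\[
G_p(v)=|v|^{m-p-2}\,dv\wedge d^cv\wedge(dd^cv)^p\wedge\omega^{n-p-1},\qquad 0\leq p\leq m-2 .
\]

\bigskip

\noindent{\bf Theorem~A.} \emph{For a negative $m$-subharmonic function $u$ on $(X,\omega)$ the following are equivalent:
\begin{enumerate}
\item $u\in\D_m$;
\item for every regularization, the measures $\HH(u_j)$ have locally bounded mass;
\item $u\in L^m_{\rm loc}$, and for every regularization the measures $G_p(u_j)$, $0\leq p\leq m-2$, have locally bounded mass;
\item near every point there is one regularization for which the measures $G_p(u_j)$, $0\leq p\leq m-2$, have locally bounded mass;
\item every point is the center of an admissible ball $B$ such that, near that point, $u$ is the limit of a decreasing sequence $\varphi_j\in\Co(B)$ with $\sup_j\int_B\HH(\varphi_j)<+\infty$.
\end{enumerate}}

\bigskip

Here $\Co(B)$ consists of the $m$-subharmonic functions that are continuous on $\overline B$ and vanish on $\partial B$. All small coordinate balls are admissible (Definition~\ref{def:adm}), and for the Euclidean metric all balls are.

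For the Euclidean metric, the equivalence of (1)--(4) was conjectured by B\l ocki~\cite{Blo05}. He proved that the gradient bounds are sufficient, and he settled the case $m=2$. The case $m=n$ is the main theorem of~\cite{Blo06}. Condition (5) is the local form of the class $\mathcal E_m$ of Lu~\cite{Lu15}, which is modeled on~\cite{Ceg04}. That class is maximal among domains that are assumed to be stable under passing to larger functions, whereas the definition of $\D_m$ makes no such assumption. The other conjecture in~\cite{Blo05}, on optimal integrability, was recently proved by Pang, Sun, Wang and Zhou~\cite{PSWZ26}; we do not use their result.

When $\omega$ is not closed and $m<n$, convolution no longer preserves $m$-subharmonicity, and integration by parts produces torsion terms without a sign. The operator was constructed for continuous functions in~\cite{KN16,GN18}, and for locally bounded functions by Ko\l odziej and Nguyen~\cite{KN26}. To our knowledge, none of the nontrivial implications in Theorem~A was known for unbounded functions in this setting.

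The proof has two ingredients. The first is a uniform boundedness principle (Proposition~\ref{prop:ubp}): condition (2) forces one mass bound for all smooth majorants of $u$. We apply it to Perron envelopes of the approximants. Envelopes were used for the same purpose in~\cite{Blo06}. The second is a monotonicity formula (Proposition~\ref{prop:mono}) for the mass weighted by the defining function of a small ball. The monotonicity of weighted masses goes back to Cegrell~\cite{Ceg04}. The new point is that this weight absorbs the torsion completely, and that the increment of the weighted mass controls the increment of the whole current $(dd^cu)^m$. This also gives the following result.

\bigskip

\noindent{\bf Theorem~B.} \emph{The class $\D_m$ is a convex cone contained in $\D_{m-1}$, and it contains every $m$-subharmonic function that majorizes one of its elements. To each $u\in\D_m$ corresponds a closed current $(dd^cu)^m$, with $(dd^cu)^m\wedge\omega^{n-m}=\HH(u)$, such that}
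\[
(dd^cv_j)^m\to(dd^cu)^m
\]
\emph{whenever the functions $v_j\geq u$ are $m$-subharmonic and converge to $u$ in $L^1_{\rm loc}$.}

\bigskip

By polarization, the mixed products $dd^cu_1\wedge\cdots\wedge dd^cu_m$ are then defined on $\D_m$ and have the same continuity property. Our last result makes the criterion explicit. Part (1) is due to B\l ocki~\cite{Blo05} for the Euclidean metric, and for part (2) with $m=n$ see~\cite{Bed93,Blo09}.

\bigskip

\noindent{\bf Theorem~C.} \emph{On any Hermitian manifold:
\begin{enumerate}
\item a $2$-subharmonic function is in $\D_2$ if and only if it is in $W^{1,2}_{\rm loc}$;
\item if $u<0$ is $m$-subharmonic and $0<a<1/m$, then $-(-u)^a\in\D_m$, and this can fail for $a=1/m$;
\item for a plurisubharmonic function, neither membership in $\D_m$ nor the current $(dd^cu)^m$ depends on $\omega$.
\end{enumerate}}

\bigskip

In Section~\ref{sec:prel} we prove the pointwise inequality that controls the torsion. Section~\ref{sec:mono} contains the monotonicity formula and the facts about envelopes. In Section~\ref{sec:mass} we introduce the local mass of an unbounded function and give two criteria for its finiteness. Theorems~A, B and~C are proved in Section~\ref{sec:domain}.

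\section{Hessian operators on Hermitian manifolds}\label{sec:prel}

We use $d^c=i(\bar\partial-\partial)$. The letter $C$ denotes constants that may depend on $\omega$, on the sets and on the cut-off functions involved, but not on the approximants, majorants or envelopes being estimated. The closure of a coordinate ball is always assumed to lie in the chart.

At a point of $X$, let $\Gamma_m=\Gamma_m(\omega)$ be the set of real $(1,1)$-forms $\alpha$ with $\alpha^k\wedge\omega^{n-k}\geq0$ for $1\leq k\leq m$. By G\aa rding's theory~\cite{Gar59}, it is a convex cone that contains the semipositive forms, and
\begin{equation}\label{eq:garding}
\alpha_1\wedge\cdots\wedge\alpha_p\wedge\omega^{n-p}\geq0\qquad\text{for }\alpha_1,\dots,\alpha_p\in\Gamma_m,\quad p\leq m .
\end{equation}

\begin{definition}
A locally integrable function $u$ is \emph{$m$-subharmonic} if it is subharmonic for the Laplacian $dd^cu\wedge\omega^{n-1}/\omega^n$, and
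\[
dd^cu\wedge\alpha_1\wedge\cdots\wedge\alpha_{m-1}\wedge\omega^{n-m}\geq0
\]
as a current, for all smooth forms $\alpha_1,\dots,\alpha_{m-1}$ with values in $\Gamma_m$.
\end{definition}

A smooth function $u$ is $m$-subharmonic exactly when $dd^cu\in\Gamma_m$. The class is preserved by sums, maxima, regularized suprema, decreasing limits, gluing, and composition with convex increasing functions. The maximum principle and Hartogs' lemma hold. We refer to~\cite{GN18,KN26} for these facts. We often use Dini's lemma in the following form: if upper semicontinuous functions $u_j$ decrease to $u$, and $u<f$ on a compact set with $f$ continuous, then $u_j<f$ on that set for large $j$.

\begin{theorem}[{\cite[Section 3]{GN18}, \cite[Proposition 2.9]{KN26}}]\label{thm:smooth}
If $u$ is $m$-subharmonic near the closure of a coordinate ball $B$, then there are smooth $m$-subharmonic functions on $\overline B$ that decrease to $u$.
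\end{theorem}

The statement in~\cite{KN26} concerns bounded $u$. The general case follows by applying it to $\max(u,-k)$ and choosing a diagonal sequence with Dini's lemma. For continuous $u$ the convergence is uniform.

The next lemma is a mixed version of~\cite[Lemma 2.3]{KN16}. It matters for us that the same mixed product appears on both sides.

\begin{lemma}\label{lem:point}
Let $0\leq p\leq m-1$ and $\alpha_1,\dots,\alpha_p\in\Gamma_m$. For every $(n-p,n-p)$-form $\Xi$,
\[
|\alpha_1\wedge\cdots\wedge\alpha_p\wedge\Xi|\leq C_n|\Xi|_\omega\;\alpha_1\wedge\cdots\wedge\alpha_p\wedge\omega^{n-p}.
\]
\end{lemma}

\begin{proof}
We work in a unitary frame and assume $p\geq1$. Let $\alpha\in\Gamma_m$ have eigenvalues $\lambda_1\geq\cdots\geq\lambda_n$. Then $\lambda_m\geq0$, $\lambda_n\geq-(n-m)\lambda_m$, and the elementary symmetric functions satisfy $S_k(\lambda)\geq\lambda_1\cdots\lambda_k$ for $k\leq m-1$; see~\cite[Section 2.1]{KN26}. Hence any product of $k$ eigenvalues with distinct indices is at most $n^kS_k(\lambda)$ in modulus. This proves the lemma for the powers $\alpha^k$, $k\leq m-1$.

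It follows that there is $\varepsilon=\varepsilon(n)>0$ such that $\omega+\gamma>0$ and
\[
\alpha^k\wedge(\omega+\gamma)^{n-k}\geq\tfrac12\,\alpha^k\wedge\omega^{n-k}\geq0,\qquad 1\leq k\leq p,
\]
for all real $(1,1)$-forms $\gamma$ with $|\gamma|\leq\varepsilon$. Thus $\Gamma_m(\omega)\subset\Gamma_p(\omega+\gamma)$. Put $\ell(\Xi)=\alpha_1\wedge\cdots\wedge\alpha_p\wedge\Xi/\omega^n$. By \eqref{eq:garding} for the metric $\omega+\gamma$, we have $\ell((\omega+\gamma)^{n-p})\geq0$. The integral of $(\omega+\gamma)^{n-p}$ over $\{|\gamma|\leq\varepsilon\}$ is invariant under the unitary group, so it equals $\kappa\,\omega^{n-p}$ for a constant $\kappa$. Therefore
\[
\int_{|\gamma|\leq\varepsilon}\big|\ell\big((\omega+\gamma)^{n-p}\big)\big|\,d\gamma=\kappa\,\ell(\omega^{n-p}).
\]
By polarization, the forms $(\omega+\gamma)^{n-p}$ span all $(n-p,n-p)$-forms. So the left-hand side, as a function of $\ell$, is a norm on the finite-dimensional dual space. The lemma follows.
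\end{proof}

By a \emph{product of degree $p$}, where $0\leq p\leq m$, we mean $T=dd^cv_1\wedge\cdots\wedge dd^cv_p$ with $m$-subharmonic $v_i$. Let $p\leq m-1$, and suppose for the moment that $v$ and the $v_i$ are smooth and $m$-subharmonic. For a test function $\eta\geq0$, Lemma~\ref{lem:point} gives
\begin{align*}
\int\eta\,dd^cv\wedge T\wedge\omega^{n-p-1}&=\int v\,dd^c(\eta\,\omega^{n-p-1})\wedge T\\
&\leq C\int_{\supp\eta}|v|\,T\wedge\omega^{n-p}.
\end{align*}
By iteration, the traces $T\wedge\omega^{n-p}$, $p\leq m$, have local masses bounded in terms of the sup norms of the $v_i$. Moreover, if $L$ is a compact neighborhood of a compact set $K$, then
\begin{equation}\label{eq:cln}
\int_K(dd^cv)^p\wedge\omega^{n-p}\leq C\|v\|_{L^\infty(L)}^{p-1}\|v\|_{L^1(L)},\qquad 1\leq p\leq m .
\end{equation}

If one factor $v_i$ of $T$ is replaced by $v_i'$, then $\langle T,\Xi\rangle$ changes by $\int(v_i'-v_i)\,T_i\wedge dd^c\Xi$, where $T_i$ is the product of the other factors. Hence Theorem~\ref{thm:smooth} extends products of degree $p\leq m$ to continuous $m$-subharmonic functions, and they are continuous under locally uniform convergence. Their traces are positive measures. For $p\leq m-1$ they have measure coefficients and satisfy the inequality of Lemma~\ref{lem:point}. This is the definition of $\HH$ for continuous functions used in~\cite{KN16,GN18}, and \eqref{eq:cln} remains valid. Until Section~\ref{sec:domain}, all products have continuous potentials.

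\begin{theorem}[{\cite[Section 3]{GN18}}]\label{thm:dir}
Let $D$ be a sufficiently small coordinate ball and let $f\in C(\partial D)$. There is an $m$-subharmonic $w\in C(\overline D)$ with $\HH(w)=0$ in $D$ and $w=f$ on $\partial D$. It majorizes every $m$-subharmonic $v\in C(\overline D)$ with $v\leq f$ on $\partial D$.
\end{theorem}

The following inequality replaces all Cauchy--Schwarz estimates.

\begin{lemma}\label{lem:convex}
Let $T$ be a product of degree $p\leq m-1$, let $f$ be a difference of two continuous $m$-subharmonic functions, and let $g\in C^1(\mathbb R)$ be convex. For every test function $\eta\geq0$,
\[
\int\eta\,g'(f)\,dd^cf\wedge T\wedge\omega^{n-p-1}\leq\int g(f)\,dd^c(\eta\,\omega^{n-p-1})\wedge T .
\]
\end{lemma}

\begin{proof}
For smooth data, $dd^cg(f)-g'(f)\,dd^cf=g''(f)\,df\wedge d^cf$ is semipositive. The inequality then follows from \eqref{eq:garding} and Stokes' theorem. The general case follows by a partition of unity and uniform approximation.
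\end{proof}

\section{Monotonicity and envelopes}\label{sec:mono}

\subsection{A monotonicity formula}

For a coordinate ball $B=\{|z|<R\}$, put $\rho=|z|^2-R^2$.

\begin{definition}\label{def:adm}
The ball $B$ is \emph{admissible} if there is $c>0$ such that
\begin{equation}\label{eq:adm}
dd^c(\rho\,\omega^{n-p-1})\wedge T\geq c\,T\wedge\omega^{n-p}\quad\text{in }B
\end{equation}
for every product $T$ of degree $p\leq m-1$.
\end{definition}

In a given chart, $B$ is admissible for all small $R$. Indeed, $dd^c\rho\geq2c\,\omega$ near the origin, with $c>0$ independent of $R$. Also
\[
dd^c(\rho\,\omega^{n-p-1})=dd^c\rho\wedge\omega^{n-p-1}+\Xi,
\]
where $|\Xi|\leq CR$ on $B$, because $|\rho|+|d\rho|\leq CR$. So \eqref{eq:adm} follows from \eqref{eq:garding} and Lemma~\ref{lem:point}.

Fix an admissible ball $B$. For $\varphi\in\Co(B)$, and for a continuous $m$-subharmonic $v\leq0$, define
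\[
M(\varphi)=\int_B(-\rho)\,\HH(\varphi),\qquad E_p(v)=|v|^{m-p}(dd^cv)^p\wedge\omega^{n-p},\quad 0\leq p\leq m .
\]

\begin{proposition}\label{prop:mono}
Let $\varphi\leq\psi$ be in $\Co(B)$, with $M(\varphi)<+\infty$. Then $M(\psi)\leq M(\varphi)$, and for every test form $\Xi$ on $B$,
\begin{equation}\label{eq:stab}
\big|\langle(dd^c\varphi)^m-(dd^c\psi)^m,\Xi\rangle\big|\leq C\|\Xi\|_{C^2}\big(M(\varphi)-M(\psi)\big).
\end{equation}
Moreover,
\begin{equation}\label{eq:energy}
\int_BE_p(\varphi)\leq C\,M(\varphi),\qquad 0\leq p\leq m-1 .
\end{equation}
\end{proposition}

\begin{proof}
Put $S=\sum_{k=0}^{m-1}(dd^c\varphi)^k\wedge(dd^c\psi)^{m-1-k}$, so that
\begin{equation}\label{eq:diff}
(dd^c\psi)^m-(dd^c\varphi)^m=dd^c\big((\psi-\varphi)S\big).
\end{equation}
We claim that
\begin{equation}\label{eq:mono}
M(\psi)+c\int_B(\psi-\varphi)\,S\wedge\omega^{n-m+1}\leq M(\varphi).
\end{equation}
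If $\psi=\varphi$ near $\partial B$, then \eqref{eq:diff} has compact support, and we may test it against $\rho\,\omega^{n-m}$. This gives
\[
M(\varphi)-M(\psi)=\int_B(\psi-\varphi)\,dd^c(\rho\,\omega^{n-m})\wedge S,
\]
and \eqref{eq:mono} follows from \eqref{eq:adm}. In general, we apply this to $\psi_\delta=\max(\psi-\delta,\varphi)$, which equals $\varphi$ near $\partial B$ and tends uniformly to $\psi$ as $\delta\to0$. Both terms on the left of \eqref{eq:mono} are masses of positive measures on an open set. They are lower semicontinuous under weak convergence, so the claim follows.

Now \eqref{eq:stab} follows from \eqref{eq:diff}, Lemma~\ref{lem:point} and \eqref{eq:mono}. The choice $\psi=0$ in \eqref{eq:mono} gives \eqref{eq:energy} for $p=m-1$.

Let $p\leq m-2$ and $q=m-p$. We use Lemma~\ref{lem:convex} with $T=(dd^c\varphi)^p$, $f=-\varphi$ and $g(t)=\max(t-\delta,0)^q$. Since $g(f)$ and $g'(f)$ have compact support in $B$, we may take $\eta=-\rho$ near that support. With \eqref{eq:adm} we obtain
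\begin{align*}
c\int_Bg(f)\,(dd^c\varphi)^p\wedge\omega^{n-p}&\leq\int_B(-\rho)\,g'(f)\,(dd^c\varphi)^{p+1}\wedge\omega^{n-p-1}\\
&\leq qR^2\int_BE_{p+1}(\varphi).
\end{align*}
Letting $\delta\to0$ gives \eqref{eq:energy} by downward induction on $p$.
\end{proof}

\subsection{Perron and rooftop envelopes}

For $h\in C(\overline B)$, let $\PP(h)$ be the largest $m$-subharmonic function on $B$ that lies below $h$. The next lemma is the usual balayage argument.

\begin{lemma}\label{lem:env}
Suppose that $\varphi_0\leq h\leq0$ for some $\varphi_0\in\Co(B)$. Then $\PP(h)\in\Co(B)$, and $\HH(\PP(h))$ vanishes on $\{\PP(h)<h\}$ and on the interior of $\{h=0\}$.
\end{lemma}

\begin{proof}
Write $\varphi=\PP(h)$, so that $\varphi_0\leq\varphi\leq h$. Given $\varepsilon>0$, choose a ball $B_1\Subset B$ with $\varphi_0>-\varepsilon$ outside $B_1$. By Theorem~\ref{thm:smooth} and Dini's lemma, there is a smooth $m$-subharmonic $v$ on $\overline B_1$ with $\varphi\leq v\leq h+\varepsilon$. Then $v-2\varepsilon<\varphi_0$ on $\partial B_1$. Let $\psi$ be $\max(v-2\varepsilon,\varphi_0)$ on $B_1$ and $\varphi_0$ elsewhere. It belongs to $\Co(B)$ and lies below $h$, so $\varphi-2\varepsilon\leq\psi\leq\varphi$. Hence $\varphi\in\Co(B)$.

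Every point of the two sets in the statement is the center of a small ball $D$ with $\max_{\overline D}\varphi\leq\min_{\overline D}h$. The function $w$ of Theorem~\ref{thm:dir} with boundary values $\varphi$ satisfies $\varphi\leq w\leq h$ on $D$. Gluing it to $\varphi$ gives a competitor for $\PP(h)$, so $w=\varphi$ on $D$.
\end{proof}

Rooftop envelopes now give a substitute for the Cegrell-type H\"older inequality. The estimate for the rooftop measure used below is known from~\cite{Dar17} for the Monge--Amp\`ere operator, and from~\cite[Section 4]{ACLR24} for the Euclidean Hessian operator.

\begin{corollary}\label{cor:sum}
If $\varphi,\psi\in\Co(B)$, then $M(\varphi+\psi)\leq2^m\big(M(\varphi)+M(\psi)\big)$.
\end{corollary}

\begin{proof}
Lemma~\ref{lem:env} applies to $\tau=\PP(\min(\varphi,\psi))$, with $\varphi_0=\varphi+\psi$. So $\HH(\tau)$ is carried by $\{\tau=\varphi\}\cup\{\tau=\psi\}$. The function $\max(\tau+\varepsilon,\varphi)$ equals $\tau+\varepsilon$ near $\{\tau=\varphi\}$, and it tends uniformly to $\varphi$ as $\varepsilon\to0$. Hence ${\bf 1}_{\{\tau=\varphi\}}\HH(\tau)\leq\HH(\varphi)$, and the same holds for $\psi$. Therefore $M(\tau)\leq M(\varphi)+M(\psi)$. Since $2\tau\leq\varphi+\psi$, Proposition~\ref{prop:mono} completes the proof.
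\end{proof}

\section{The local mass}\label{sec:mass}

For each admissible ball $B$, let $B'$ be the concentric ball of half the radius. Fix $\chi\in C_c^\infty(B)$ with $0\leq\chi\leq1$ and $\chi=1$ on $B'$, and put $K=\supp\chi$. For a continuous $m$-subharmonic $v\leq0$ on $B$, define
\[
\widehat v=\PP(\chi v).
\]
Lemma~\ref{lem:env} applies, with $\varphi_0$ a large multiple of $\rho$. Since $v\leq\chi v$, we obtain
\begin{equation}\label{eq:hat}
\widehat v\in\Co(B),\qquad v\leq\widehat v,\qquad\widehat v=v\ \text{ on }B',\qquad\supp\HH(\widehat v)\subset K .
\end{equation}
In particular, $M(\widehat v)$ is finite and comparable to $\int_K\HH(\widehat v)$. The map $v\mapsto\widehat v$ is positively homogeneous, and $\widehat v\leq\widehat w$ if $v\leq w$ on $K$.

\begin{definition}
Let $u<0$ be $m$-subharmonic near $\overline B$. A \emph{majorant} of $u$ is a continuous $m$-subharmonic function $v$ on $B$ with $u\leq v\leq0$. The \emph{local mass} of $u$ is
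\[
\M(u)=\sup\{M(\widehat v): v\text{ is a majorant of }u\}.
\]
\end{definition}

By Theorem~\ref{thm:smooth}, there are smooth negative majorants that decrease to $u$. Since $u<0$, every majorant $v$ satisfies
\begin{equation}\label{eq:strict}
u<\lambda v\qquad\text{for }0<\lambda<1 .
\end{equation}

\begin{lemma}\label{lem:limit}
If majorants $u_j$ decrease to $u$, then $M(\widehat u_j)$ increases to $\M(u)$. If $w\leq0$ is continuous and $m$-subharmonic on $B$, and $u<w$ on $K$, then $M(\widehat w)\leq\M(u)$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:mono}, $M(\widehat u_j)$ increases to some $A\leq\M(u)$. By Dini's lemma, $u_j\leq w$ on $K$ for large $j$, so $M(\widehat w)\leq A$. Taking $w=\lambda v$ for a majorant $v$ gives $\lambda^mM(\widehat v)\leq A$. Hence $A=\M(u)$.
\end{proof}

\subsection{Energy estimates}

The next lemma extends an estimate of B\l ocki~\cite{Blo05,Blo06} to Hermitian metrics.

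\begin{lemma}\label{lem:dom}
Let $L\subset U$ be a compact neighborhood of a compact set $F$, where $U$ is open. If $w\leq v\leq0$ are continuous and $m$-subharmonic on $U$, then
\[
\int_F\HH(v)\leq C\sum_{p=0}^m\int_LE_p(w).
\]
\end{lemma}

\begin{proof}
For $k+l\leq m$, put
\[
I_{k,l}(F)=\int_F|w|^{m-k-l}(dd^cw)^k\wedge(dd^cv)^l\wedge\omega^{n-k-l}.
\]
Let $l\geq1$ and $q=m-k-l$. We apply Lemma~\ref{lem:convex} with $T=(dd^cw)^k\wedge(dd^cv)^{l-1}$, with $f=v-2w$, and with a convex $g\in C^1(\mathbb R)$ such that $g(t)=t^{q+1}$ for $t\geq0$. Take $\eta=1$ on $F$, with support in a slightly larger compact set $F'$. Since $|w|\leq f\leq2|w|$, Lemma~\ref{lem:point} gives
\[
I_{k,l}(F)\leq C\big(I_{k+1,l-1}(F')+I_{k,l-1}(F')\big).
\]
Starting from $I_{0,m}(F)$ and using this $m$ times, we arrive at the integrals $I_{p,0}(L)=\int_LE_p(w)$.
\end{proof}

\begin{lemma}\label{lem:grad}
Let $(u_j)$ be a negative regularization of $u$ on $U$. The measures $G_p(u_j)$, $0\leq p\leq m-2$, have locally bounded mass if and only if the measures $E_p(u_j)$, $0\leq p\leq m$, do.
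\end{lemma}

\begin{proof}
Let $v=u_j$, $0\leq p\leq m-2$ and $q=m-p$. Then
\[
dd^c|v|^q\wedge(dd^cv)^p\wedge\omega^{n-p-1}=q(q-1)\,G_p(v)-q\,E_{p+1}(v).
\]
For a test function $\eta\geq0$, Stokes' theorem and Lemma~\ref{lem:point} give
\begin{equation}\label{eq:grad}
\Big|(q-1)\int\eta\,G_p(v)-\int\eta\,E_{p+1}(v)\Big|\leq C\int_{\supp\eta}E_p(v).
\end{equation}
In the same way, $\int\eta\,E_m(v)\leq C\int_{\supp\eta}E_{m-1}(v)$. So bounds on the $E_p$ imply bounds on the $G_p$.

The converse follows by induction on $p$, once $E_0(u_j)=|u_j|^m\omega^n$ is controlled. The bound on $G_0(u_j)$ says that the gradients of $|u_j|^{m/2}$ are bounded in $L^2_{\rm loc}$. In each ball, these functions are uniformly bounded on a set of positive measure, since $|u_j|\leq|u|$. The Poincar\'e inequality therefore bounds them in $L^2_{\rm loc}$.
\end{proof}

\begin{proposition}\label{prop:finite}
For a negative $m$-subharmonic function $u$ on $X$ the following are equivalent:
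\begin{enumerate}
\item[(M)] $\M(u)<+\infty$ for every admissible ball $B$;
\item[(E)] every point has a neighborhood $U$ on which $u$ is a decreasing limit of continuous $m$-subharmonic functions $w_j\leq0$, with $\sup_j\int_UE_p(w_j)<+\infty$ for $0\leq p\leq m$.
\end{enumerate}
Moreover, every majorant $v$ of $u$ on an admissible ball $B$ satisfies
\begin{equation}\label{eq:Ebound}
\int_{B'}E_p(v)\leq C\,\M(u),\qquad 0\leq p\leq m .
\end{equation}
\end{proposition}

\begin{proof}
Inequality \eqref{eq:Ebound} follows from \eqref{eq:hat} and \eqref{eq:energy}, and it shows that (M) implies (E).

Assume (E). Cover $K$ by finitely many compact sets $F$, each contained in an open set $V\Subset B\cap U$, with $U$ as in (E). If $v$ is a majorant of $u$, then so is $\widehat v$. By \eqref{eq:strict} and Dini's lemma, $2w_j\leq\widehat v$ on $\overline V$ for large $j$. Lemma~\ref{lem:dom} bounds $\int_F\HH(\widehat v)$ independently of $v$. This proves (M).
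\end{proof}

\subsection{A uniform boundedness principle}

The idea of the next proof is that a function of very large mass can be inserted into a regularization with a very small coefficient.

\begin{proposition}\label{prop:ubp}
Let $u$ be a negative $m$-subharmonic function on $X$. If $\HH(u_j)$ has locally bounded mass for every regularization of $u$, then $u$ satisfies {\rm(M)}.
\end{proposition}

\begin{proof}
Let $B$ be admissible. Choose a ball $B_1\Subset B$ and a compact neighborhood $L\subset B_1$ of $K$. Let $\mathcal A$ be the set of smooth $m$-subharmonic functions $\varphi$ on $\overline B_1$ with $2u\leq\varphi\leq0$. We claim that
\begin{equation}\label{eq:ubp}
\sup_{\varphi\in\mathcal A}\int_L\HH(\varphi)<+\infty .
\end{equation}

Suppose not, and fix a negative regularization $(u_j)$ on $\overline B$. We construct smooth negative $m$-subharmonic functions $w_j>u$ on $\overline B_1$, starting from $w_0=u_1/2$. Given $w_{j-1}$, make the following choices in order:
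\begin{itemize}
\item an index $k\geq j$ with $u_k<w_{j-1}$ on $\overline B_1$, by Dini's lemma;
\item a number $0<\varepsilon<1/(3j)$ with $(1-3\varepsilon)u_k<w_{j-1}$ on $\overline B_1$;
\item a function $\varphi\in\mathcal A$ with $\varepsilon^m\int_L\HH(\varphi)\geq j$.
\end{itemize}
Put $w_j=(1-3\varepsilon)u_k+\varepsilon\varphi$. Then $w_j\geq(1-\varepsilon)u$, so $w_j>u$. Also
\[
w_j<w_{j-1}\qquad\text{and}\qquad w_j\leq(1-1/j)\,u_j .
\]
Thus $(w_j)$ is a regularization of $u$ on $B_1$. By \eqref{eq:garding}, $\HH(w_j)\geq\varepsilon^m\HH(\varphi)$, and hence $\int_L\HH(w_j)\geq j$. This contradiction proves \eqref{eq:ubp}.

Now let $v$ be a majorant of $u$. Then $u\leq\widehat v\leq0$, and $u$ is bounded away from zero on $\overline B_1$. By Theorem~\ref{thm:smooth}, after subtracting small constants, $\widehat v$ is a uniform limit on $\overline B_1$ of functions in $\mathcal A$. So $\int_K\HH(\widehat v)$ is at most the supremum in \eqref{eq:ubp}, and $\M(u)<+\infty$.
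\end{proof}

\section{The domain of definition}\label{sec:domain}

\subsection{B\l ocki's conjecture}

We first construct the limit current, with a quantitative estimate.

\begin{proposition}\label{prop:current}
If $u$ satisfies {\rm(M)}, then there is a closed current $(dd^cu)^m$ on $X$ such that $(dd^cu_j)^m\to(dd^cu)^m$ for every regularization. If $B$ is admissible, $v$ is a majorant of $u$ on $B$, and $\Xi$ is a test form on $B'$, then
\begin{equation}\label{eq:quant}
\big|\langle(dd^cu)^m-(dd^cv)^m,\Xi\rangle\big|\leq C\|\Xi\|_{C^2}\big(\M(u)-M(\widehat v)\big).
\end{equation}
\end{proposition}

\begin{proof}
Fix a negative regularization $(u_j)$ on $B$. The numbers $M(\widehat u_j)$ increase to the finite limit $\M(u)$. By \eqref{eq:stab}, the currents $(dd^c\widehat u_j)^m$ converge. Hence $(dd^cu_j)^m$ converges on $B'$ to a closed current $\Theta$.

Let $v$ be a majorant and $0<\lambda<1$. By \eqref{eq:strict} and Dini's lemma, $\widehat u_j\leq\lambda\widehat v$ for large $j$. So \eqref{eq:stab} gives
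\[
\big|\langle(dd^cu_j)^m-\lambda^m(dd^cv)^m,\Xi\rangle\big|\leq C\|\Xi\|_{C^2}\big(M(\widehat u_j)-\lambda^mM(\widehat v)\big).
\]
Letting $j\to+\infty$ and then $\lambda\to1$, we obtain \eqref{eq:quant} with $\Theta$ in place of $(dd^cu)^m$. By Lemma~\ref{lem:limit}, every other regularization on $B$ has the same limit $\Theta$ on $B'$.

Every point is the center of arbitrarily small admissible balls. Hence the local limits agree on overlaps, and the convergence holds for regularizations on arbitrary open sets.
\end{proof}

\begin{proof}[Proof of Theorem~A]
We show that each of the five conditions is equivalent to (M).

A weakly convergent sequence of positive measures has locally bounded mass, so (1) implies (2). By Proposition~\ref{prop:ubp}, (2) implies (M). By Proposition~\ref{prop:current}, (M) implies (1), with $\HH(u)=(dd^cu)^m\wedge\omega^{n-m}$.

Assume (M), and let $(u_j)$ be a negative regularization on $U$. Applying \eqref{eq:Ebound} on admissible balls $B\Subset U$, we see that all the $E_p(u_j)$ have locally bounded mass. The case $p=0$ gives $u\in L^m_{\rm loc}$, and Lemma~\ref{lem:grad} gives the rest of (3). By Theorem~\ref{thm:smooth}, (3) implies (4). By Lemma~\ref{lem:grad}, (4) implies (E), and hence (M).

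Finally, if (M) holds and $(u_j)$ is a negative regularization on an admissible ball, then $\varphi_j=\widehat u_j$ satisfies (5), by \eqref{eq:hat}. Conversely, (5) and \eqref{eq:energy} imply (E), and hence (M).
\end{proof}

\subsection{Structure of the domain}

\begin{proof}[Proof of Theorem~B]
All statements are local, so after subtracting constants we may assume that the functions are negative. The class $\D_m$ is clearly a cone. If $u\leq v<0$, then $\M(v)\leq\M(u)$ by definition, so $u\in\D_m$ implies $v\in\D_m$.

Let $u,v\in\D_m$, with negative regularizations $(u_j)$ and $(v_j)$ on $B$. Since $\widehat u_j+\widehat v_j\leq\widehat{u_j+v_j}$, Proposition~\ref{prop:mono}, Corollary~\ref{cor:sum} and Lemma~\ref{lem:limit} give
\[
\M(u+v)\leq2^m\big(\M(u)+\M(v)\big).
\]
Thus $\D_m$ is convex.

The class $\D_1$ contains all subharmonic functions, because $\operatorname{H}_1$ is linear. For $m\geq3$, replacing $m$ by $m-1$ divides $G_p(u_j)$ by $|u_j|\geq|u_1|>0$. So $\D_m\subset\D_{m-1}$ follows from condition (4) of Theorem~A.

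It remains to prove the continuity. Let $u\in\D_m$, and let $v$ be $m$-subharmonic near $\overline B$ with $u\leq v<0$. Applying \eqref{eq:quant} along a regularization of $v$, we get
\[
\big|\langle(dd^cu)^m-(dd^cv)^m,\Xi\rangle\big|\leq C\|\Xi\|_{C^2}\big(\M(u)-\M(v)\big)
\]
for test forms $\Xi$ on $B'$. Now let $v_j\geq u$ converge to $u$ in $L^1_{\rm loc}$. Let $w$ be a majorant of $u$, and let $0<\lambda<1$. By Hartogs' lemma and \eqref{eq:strict}, for large $j$ we have $v_j<0$ on $\overline B$ and $v_j<\lambda w$ on $K$. Lemma~\ref{lem:limit} then gives
\[
\lambda^mM(\widehat w)\leq\M(v_j)\leq\M(u).
\]
Hence $\M(v_j)\to\M(u)$, and $(dd^cv_j)^m\to(dd^cu)^m$ on $B'$.
\end{proof}

\subsection{Explicit criteria}

\begin{proof}[Proof of Theorem~C]
\emph{Part (1).} We may assume that $u<0$. For $m=2$ the only gradient term is $G_0(v)=dv\wedge d^cv\wedge\omega^{n-1}$. So Theorem~A gives $\D_2\subset W^{1,2}_{\rm loc}$.

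Conversely, let $u\in W^{1,2}_{\rm loc}$, let $(u_j)$ be a negative regularization, and let $\eta$ be a real test function. Since $|u_j|\leq|u|$, one integration by parts gives
\[
\int\eta^2E_1(u_j)\leq\int\eta^2|u|\,dd^cu_j\wedge\omega^{n-1}\leq C\|\eta\nabla u_j\|_{L^2},
\]
where $C$ depends on the local $W^{1,2}$ norm of $u$. By \eqref{eq:grad},
\[
\|\eta\nabla u_j\|_{L^2}^2\leq C\big(\|\eta\nabla u_j\|_{L^2}+1\big).
\]
So condition (4) of Theorem~A holds.

\emph{Part (2).} Working locally and multiplying $u$ by a constant, we may assume that $u$ has a regularization with $u_j\leq-1$. The functions $w_j=-(-u_j)^a$ form a regularization of $-(-u)^a$, and $E_0(w_j)\leq|u|\,\omega^n$.

For $t\geq1$, let $\gamma_t$ be the convex increasing function that equals $-(-s)^a$ on $[-4t,-t/2]$, is constant to the left of this interval, and is continued by its tangent line to the right. The function $f=\gamma_t(u_j)-\gamma_t(0)$ is continuous and $m$-subharmonic, and
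\[
|f|\leq Ct^a,\qquad|f|\leq Ct^{a-1}|u| .
\]
Moreover, $f-w_j$ is constant near $\{t\leq|u_j|\leq2t\}$. For a compact set $F$ and $1\leq p\leq m$, inequality \eqref{eq:cln} gives
\[
\int_{F\cap\{t\leq|u_j|\leq2t\}}E_p(w_j)\leq Ct^{a(m-p)}\,t^{a(p-1)}\,t^{a-1}=Ct^{am-1},
\]
where $C$ depends on the local $L^1$ norm of $u$. Since $am<1$, summing over $t=1,2,4,\dots$ gives a bound independent of $j$. Thus (E) holds, and $-(-u)^a\in\D_m$.

By condition (3) of Theorem~A with $p=0$, every negative $w\in\D_m$ satisfies $|w|^{m/2}\in W^{1,2}_{\rm loc}$. Take $u=\log|z_1|$ in a small coordinate ball about the origin, and $w=-(-u)^{1/m}$. Then $|w|^{m/2}=(-\log|z_1|)^{1/2}$, which is not in $W^{1,2}_{\rm loc}$. So $w\notin\D_m$.

\emph{Part (3).} The standard convolutions $u_j$ of a negative plurisubharmonic function in a chart form a regularization for every metric. The forms $du_j\wedge d^cu_j\wedge(dd^cu_j)^p$ are positive, so the measures $G_p(u_j)$ for two metrics are locally comparable. By Theorem~A, condition (3) for one metric implies condition (4) for the other. For both metrics, $(dd^cu)^m$ is the limit of $(dd^cu_j)^m$.
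\end{proof}

\end{document}
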